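\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\bd{\partial}
\def\ca{\mathcal A}
\def\cl{\mathcal L}
\def\DS{\mathcal{HDS}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\curl{\operatorname{curl}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\arctanh{\operatorname{arctanh}}

\title{Tube radii and the size of hyperbolic Dehn surgery space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hyperbolic Dehn surgery space of an orientable, finite volume hyperbolic $3$-manifold contains every generalized surgery coefficient of normalized length at least $4.7$. The constant obtained by Hodgson and Kerckhoff was $7.5832$, and the figure-eight knot rules out any constant below $2.843$. We also sharpen the upper bounds on the loss of volume and on the lengths of core geodesics.

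The proof rests on a new boundary condition for harmonic deformations of manifolds with tubular boundary. It leads to a differential inequality for the tube radius itself.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact, orientable $3$-manifold with torus boundary components $T_1,\dots,T_m$, $m\ge1$, whose interior has a complete hyperbolic metric of finite volume. Thurston \cite{Th} deformed this metric to incomplete ones, each having a \emph{generalized Dehn surgery coefficient} $c=(c_1,\dots,c_m)$ with $c_j\in H_1(T_j;\R)$. If the $c_j$ are primitive integral classes, the completion is the corresponding Dehn filling, and the cores of the solid tori are geodesics. Rational classes give cone manifolds. The coefficients that occur form \emph{hyperbolic Dehn surgery space} $\DS(X)$, and Thurston proved that this set contains a neighborhood of infinity.

Hodgson and Kerckhoff found that the size of this neighborhood can be bounded independently of $X$. Rescale a horospherical cross section of the $j$th cusp to have area $1$, and let $\hat L_j$ be the length of $c_j$ in the resulting Euclidean norm on $H_1(T_j;\R)$. The \emph{normalized length} $\hat L=\hat L(c)$ is defined by
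$$\frac1{\hat L^2}=\sum_j\frac1{\hat L_j^2}.$$
They proved that $c\in\DS(X)$ whenever $\hat L>7.5832$ \cite[Theorems 1.1 and 1.2]{HK3}. For a simple closed curve on a single cusp they had earlier obtained $7.515$ \cite{HK2}. We know of no smaller constant in the literature; the effective theory of Futer, Purcell and Schleimer \cite{FPS}, for instance, starts from $7.5832$. We prove the following.

\begin{theorem}\label{one}
If $X$ has one boundary component, then $\DS(X)$ contains every $c\in H_1(\bd X;\R)$ with $\hat L(c)\ge4.7$.
\end{theorem}

Two slopes of normalized length less than $4.7$ have intersection number at most $22$. By \cite[Lemma 8.2]{Ag}, at most $24$ slopes are therefore excluded, in place of the $60$ of \cite{HK2}. If one asks only that the filled manifold be hyperbolic, the sharp count is $10$ \cite{LM}. That result does not say that the core is a geodesic, and it does not treat real coefficients.

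The same constant works with several cusps.

\begin{theorem}\label{many}
Let $m\ge1$ and suppose that $\hat L(c)\ge4.7$. Then $c\in\DS(X)$. Moreover, the complete structure deforms to a structure with coefficient $c$ through structures with coefficients $\frac{2\pi}{\alpha}c$, $0<\alpha\le2\pi$, all of tube radius greater than $R_0=\arctanh(1/\sqrt3)$.
\end{theorem}

The proof works for all $\hat L>2\pi(3/2)^{13/16}(2\sqrt3)^{-1/2}=4.6930\ldots$. We do not determine the optimal constant. The $(4,1)$ filling of the figure-eight knot complement is not hyperbolic \cite{Th}, and this slope has $\hat L^2=28/(2\sqrt3)$. So the optimal constant lies between $2.843$ and $4.694$, and we do not know whether the lower value is the true one.

We also get better control of the filled manifold.

\begin{theorem}\label{volume}
For the structure given by Theorem \ref{many}, the decrease in volume $\Delta V$ and the total visual area $\ca$ of the tubes satisfy
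$$\Delta V\le\frac{\pi^2}{8.12}\,\log\frac{\hat L^2}{\hat L^2-8.12},\qquad \ca\le\frac{4\pi^2}{\hat L^2-8.12}.$$
For a smooth filling, the total length of the core geodesics is at most $2\pi/(\hat L^2-8.12)$.
\end{theorem}

At $\hat L=7.5832$ this gives $\Delta V<0.186$ and core length less than $0.128$, compared with $0.198$ and $0.157$ in \cite{HK3}. The upper bound on core length in \cite{FPS} is $2\pi/(\hat L^2-28.78)$, for $\hat L\ge7.823$.

\medskip
We now describe the argument. As in \cite{HK2,HK3}, the task is to keep the tube radius $R$ above $R_0$ while $\alpha$ increases. In those papers harmonic forms control $\ca$, and a packing estimate then bounds $R$ in terms of $\ca$. Most of the loss occurs in the packing estimate. We instead differentiate the length $2R$ of a shortest arc from the singular set to itself. Such arcs were proposed as a tool for studying Dehn surgery space by Dowty \cite{Do}. Bounding changes in geometry by the $L^2$ norm of the harmonic form is also the method of \cite{Pu,FPS}, where it is done with pointwise estimates.

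The new ingredient is the boundary condition. Hodgson and Kerckhoff choose theirs so that the correction term in the Weitzenb\"ock formula has the right sign. In Section \ref{weitz} we diagonalize this term, and in Section \ref{bvalues} we show that it can be minimized in every Fourier mode. It then controls the Dirichlet integral of the normal displacement of the boundary. In Section \ref{ortho} we combine this with the energy in the narrow gap between two touching tubes, and obtain a lower bound for the derivative of $R$. Section \ref{applic} integrates this inequality.

The initial condition comes from the theorem of Gabai, Haraway, Meyerhoff, Thurston and Yarmola \cite{GHMTY} that a maximal cusp has boundary area at least $2\sqrt3$. Its proof is computer assisted. With the bound $3.35$ given by the method of Cao and Meyerhoff \cite{CM} our constant would be $4.78$, and with Adams' elementary bound $\sqrt3$ \cite{Ad} it would be $6.64$.

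\section{Preliminary Material}\label{prelim}

The setting is that of \cite{HK1,HK3}.

\subsection{Tubes}
Let $\hat M$ be the interior of $X$ with an incomplete hyperbolic structure of the kind above. Its $j$th end is a tube with metric
$$dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,d\zeta^2,\qquad z=\zeta+i\theta\in\C/\Lambda_j,$$
where $\Lambda_j$ is the lattice of complex lengths $\cl(\gamma)$, $\gamma\in\pi_1(T_j)$. The \emph{singular set} is $r=0$. The \emph{visual area} $\ca_j$ is the area of $\C/\Lambda_j$, and $\ca=\sum\ca_j$. The Dehn surgery coefficient is the class on which the real linear extension of $\cl$ equals $2\pi i$ at each end.

The \emph{tube radius} $R$ is the supremum of the $r$ for which the tubes of radius $r$ are embedded and disjoint. For $r<R$, removing the open tubes leaves a compact manifold $M_r$ with tubular boundary, whose components we again call $T_j$. We use the abbreviations
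$$k=\coth r,\quad \tau=\tanh r,\quad y=\frac1{\cosh2r},\quad \sigma=\tanh2r=\sqrt{1-y^2}=(1+y)\tau .$$
Thus $\tau^2=(1-y)/(1+y)$. The conditions $r\ge R_0$, $k^2\le3$ and $y\le\frac12$ are equivalent.

A geodesic arc with both ends on the singular set has length at least $2R$, since it must cross a tube at each end. Hence each tube extends to a local isometry $(0,2R)\times\C/\Lambda_j\to\hat M$. The tubes of radius $R$ are tangent at some point, and the two radii through this point form a \emph{shortest orthogeodesic}, of length $2R$. Under small changes of the structure this arc persists, its length being the distance between two developed axes. Embedded tubes also persist, so $R$ varies continuously.

\subsection{Radial deformations}
A \emph{radial family} consists of structures $\hat M_\alpha$ with coefficients $\frac{2\pi}\alpha c$, so that $\cl(c_j)=i\alpha$. A dot denotes $\alpha\,d/d\alpha$. We use four known facts.
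\begin{enumerate}
\item[(F1)] A smooth radial family exists for small $\alpha$. As $\alpha\to0$ it converges to the complete structure, and $\ca/\alpha^2\to1/\hat L^2$ (\cite{Th}, \cite[Proposition 5.5]{HK3}).
\item[(F2)] Near a structure with $R_0<R<\infty$, the structures are smoothly parametrized by their Dehn surgery coefficients \cite[Theorems 1.4 and 5.3]{HK3}.
\item[(F3)] If $R>R_0$, then $\dot\ca/\ca\le2+1/\sinh^2R$, and the volume satisfies $\dot V=-\ca/2$ \cite[Proposition 5.5 and Lemma 5.9]{HK3}.
\item[(F4)] If a smooth radial family has $R>R_0$ for $0<\alpha<\alpha_1\le2\pi$, then as $\alpha\to\alpha_1$ it converges geometrically to a structure with coefficient $\frac{2\pi}{\alpha_1}c$.
\end{enumerate}
Fact (F4) is what is proved in \cite[Theorem 5.8]{HK3}. The statement there assumes an upper bound on $\ca$, but this serves only to ensure the lower bound on $R$, which is all that the proof uses.

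\subsection{Infinitesimal deformations}
The flat bundle $E$ of infinitesimal isometries is $TM_r\otimes\C$, with
$$d_Es(Y)=\nabla_Ys+i\,s\times Y .$$
The real and imaginary parts of a parallel section are Killing fields. The complex bilinear extension $\langle\ ,\ \rangle$ of the metric is parallel. We regard an $E$-valued $1$-form $\omega$ as a complex $2$-tensor, $\omega(Y,Y')=\langle\omega(Y),Y'\rangle$. The skew part of $d_Es$ corresponds to the vector field
$$\mathcal Ps=\curl s+2is.$$

In a tube let $e_0,e_1,e_2$ be the oriented orthonormal frame in the directions $r,\theta,\zeta$, and let $\bd_l$ be the derivative along $e_l$. Write $s=he_0+s_1e_1+s_2e_2$ and $g=ks_1+is_2$. The components $\omega_{ll'}=\omega(e_l,e_{l'})$ of $\omega=d_Es$ with $l=1,2$ are
\begin{equation}\label{comp}
\begin{aligned}
\omega_{11}&=\bd_1s_1+kh,&\omega_{12}&=\bd_1s_2+ih,&\omega_{10}&=\bd_1h-g,\\
\omega_{21}&=\bd_2s_1-ih,&\omega_{22}&=\bd_2s_2+\tau h,&\omega_{20}&=\bd_2h+i\tau g.
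\end{aligned}
\end{equation}
The following two sections are parallel, and $\langle J,N\rangle=0$:
$$J=\cosh r\,e_2-i\sinh r\,e_1,\qquad N=\cosh z\,e_0+i\sinh z\,(\cosh r\,e_1+i\sinh r\,e_2).$$
Here $J$ generates translation along the axis of the tube, and $N$ generates translation along the radial line $z=0$.

Consider a radial family. The real linear map $\C\to\C$ taking $\cl(\gamma)$ to $\dot\cl(\gamma)$ for $\gamma\in\pi_1(T_j)$ fixes $i$. So it has the form $z\mapsto z-Z_j\zeta$ with $Z_j\in\C$. Define a function $q_j$ of $r$ by $Z_j=1-k^2+2kq_j$, and put
$$s^j=(z-Z_j\zeta)J+(q_j-k)e_0 .$$
Then $d_Es^j$ is the \emph{standard form} of \cite{HK1,HK2}. It is symmetric: its mixed components $\omega_{l0}$, $\omega_{0l}$ ($l=1,2$) vanish, and
\begin{equation}\label{std}
\omega_{11}=1-k^2+kq_j,\quad\omega_{12}=\omega_{21}=iq_j,\quad\omega_{22}=k^2-1-(2k-\tau)q_j .
\end{equation}

The derivative of the holonomy is a cocycle with values in the parallel sections of $E$ on the universal cover of $M_r$. Choose a smooth section $\tilde s$ on this cover whose failure to be equivariant is this cocycle. A lift of $T_j$ develops onto a cylinder about an axis that moves with $\alpha$. Let $\Xi$ be a parallel section giving the velocity of this axis. Both $\tilde s-\Xi$ and $s^j$ change by $\dot\cl(\gamma)J$ under $\gamma\in\pi_1(T_j)$. After adding an equivariant section, we may therefore assume that
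\begin{equation}\label{lift}
\tilde s=\Xi+s^j\quad\text{near each lift of }T_j .
\end{equation}
The infinitesimal deformation is represented by each of the forms $\omega=d_E(\tilde s+s)$, where $s$ is a section of $E$ over $M_r$.

\section{The Weitzenb\"ock boundary term}\label{weitz}

We first recall the Weitzenb\"ock formula of \cite{HK1}, in complex notation.

\begin{lemma}\label{energy}
A closed symmetric form $\omega$ on $M_r$ is traceless, and
$$\|\omega\|^2=b(\omega):=\int_{\bd M_r}\Im\sum_{l=0}^2\omega_{1l}\bar\omega_{2l}\;dA .$$
\end{lemma}

\begin{proof}
Let $D$ be the exterior covariant derivative. The equation $d_E\omega=0$ reads $*D\omega=i\big((\tr\omega)I-\omega^t\big)$. The left side is traceless when $\omega$ is symmetric, so $\tr\omega=0$ and $*D\omega=-i\omega$. Hence $d\langle\omega\wedge\bar\omega\rangle=-2i|\omega|^2\,d\mathrm{vol}$. Apply Stokes' theorem, noting that $e_0$ points into $M_r$.
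\end{proof}

Suppose that $\omega=d_E(\tilde s+s)$ is symmetric. Near $T_j$ we have $\omega=d_Es^j+d_Es$, so $d_Es$ is symmetric there. In particular
\begin{equation}\label{curl}
\bd_1s_2-\bd_2s_1=-2ih .
\end{equation}
Expand functions on the flat torus $T_j$ in the orthonormal basis of exponentials, so that $\bd_l$ acts on the mode $\xi=(\xi_1,\xi_2)$ as $i\xi_l$. For $\xi\neq0$ put
$$P=k\xi_1+i\xi_2,\qquad p=\tau|P|^2=k\xi_1^2+\tau\xi_2^2,\qquad f_\xi=g_\xi/(iP).$$
Using \eqref{curl}, and dropping the subscript $\xi$, we find
\begin{equation}\label{coords}
s_1=i\xi_1f+\frac{2ih}P,\qquad s_2=i\xi_2f-\frac{2kh}P .
\end{equation}
Thus $(f,h)$ are linear coordinates on the plane of values $(s_1,s_2)$ of this mode, and
\begin{equation}\label{flux}
\Im(s_1\bar s_2)=-2\Re(f\bar h)-4k|h|^2/|P|^2 .
\end{equation}

\begin{proposition}\label{diag}
Suppose that the constant mode of $s$ on each $T_j$ is a multiple of $J$. Then $b(\omega)=\sum_j\big(b^0_j+\sum_{\xi\ne0}b_\xi\big)$, where
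\begin{align*}
b_j^0&=(2+1/y)\,\ca_j\,\big(q_*^2-|q_j-q_*|^2\big),\qquad q_*=\frac{ky}{1+2y},\\
b_\xi&=p|f_\xi|^2-2|\xi|^2\Re(f_\xi\bar h_\xi)-\big(4|\xi|^2/p-k-\tau\big)|h_\xi|^2 .
\end{align*}
If $r\ge R_0$, then $b_\xi\le p|f_\xi|^2-2|\xi|^2\Re(f_\xi\bar h_\xi)$.
\end{proposition}

\begin{proof}
Distinct modes are orthogonal for $b$, and the constant mode of $s$ contributes nothing because $J$ is parallel. By \eqref{std}, the integrand for the standard form is $2(k^2-1)\Re q_j-(3k-\tau)|q_j|^2$. Multiplying by the area $\ca_j\sinh r\cosh r$ gives $\ca_j\big(2k\Re q_j-(2+1/y)|q_j|^2\big)=b_j^0$.

Next substitute \eqref{comp} into $b$. Terms of the form $\Im(\bd_1v\,\bd_2\bar v)$ integrate to zero. After integrating by parts, the terms with one derivative are $\Im(\bar h\,\cdot)$ applied to
$$(i\bd_1s_1-k\bd_2s_1)+(\tau\bd_1s_2+i\bd_2s_2)+(i\tau\bd_1g+\bd_2g)=2i(\bd_1s_1+\bd_2s_2).$$
This gives the following complex form of \cite[Theorem 3.5]{HK3} for tubular boundary:
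$$b(d_Es)=\int\Big(\tau|g|^2+(k+\tau)|h|^2+2\Re\big(\bar h\,(\bd_1s_1+\bd_2s_2)\big)\Big)dA .$$
By \eqref{coords}, in the mode $\xi$ we have $\bd_1s_1+\bd_2s_2=-|\xi|^2f-2h(\xi_1+ik\xi_2)/P$. The real part of $(\xi_1+ik\xi_2)/P$ is $|\xi|^2/p$, and the formula for $b_\xi$ follows. Finally $4|\xi|^2/p\ge4\tau\ge k+\tau$ when $k^2\le3$.
\end{proof}

For a given normal displacement $h_\xi$, the term $b_\xi$ is smallest when $f_\xi=|\xi|^2h_\xi/p$. For $r\ge R_0$ it is then at most $-|\xi|^4|h_\xi|^2/p$. We next show that this condition can be imposed.

\section{Boundary Values}\label{bvalues}

It is enough to make $\omega$ symmetric, which is a first order problem. We solve it by the duality argument for dissipative boundary conditions, as in \cite{LP}.

\begin{theorem}\label{hodge}
Let $\beta_\xi$ be complex numbers indexed by the nonzero modes of the tori $T_j$, all but finitely many equal to zero. Then there is a section $s$ of $E$, smooth on $M_r$ up to the boundary, such that $\omega=d_E(\tilde s+s)$ is symmetric, the constant mode of $s$ on each $T_j$ is a multiple of $J$, and
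$$f_\xi=\frac{|\xi|^2}{p}\,h_\xi+\beta_\xi\qquad(\xi\ne0).$$
\end{theorem}

\begin{proof}
The symmetry of $\omega$ is an equation $\mathcal Ps=\psi$ with $\psi$ smooth. For $\xi\ne0$ let $W_\xi\subset\C^2$ be the line of values $(s_1,s_2)$ given by \eqref{coords} with $f=|\xi|^2h/p$. Let $W_0$ be the line spanned by $(-i\sinh r,\cosh r)$. On each of these lines $\Im(s_1\bar s_2)\le0$; for $\xi\neq0$ this follows from \eqref{flux}.

Subtracting a smooth field to absorb the $\beta_\xi$, it suffices to solve $\mathcal Ps=\psi$, for an arbitrary smooth $\psi$, with each mode of $(s_1,s_2)$ on $\bd M_r$ lying in $W_\xi$. The constant mode of $h$ in the original problem then vanishes by \eqref{curl}.

Put $\mathcal P^*=\curl-2i$. For smooth fields, Green's formula for the Hermitian $L^2$ product is
$$(\mathcal Ps,\varphi)-(s,\mathcal P^*\varphi)=-\int_{\bd M_r}(s_1\bar\varphi_2-s_2\bar\varphi_1)\,dA .$$
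Taking $\varphi=s$ gives $\Im(\mathcal Ps,s)=2\|s\|^2-\int\Im(s_1\bar s_2)\,dA$. Hence
\begin{equation}\label{apriori}
2\|s\|\le\|\mathcal Ps\|
\end{equation}
for smooth $s$ satisfying the boundary conditions. The annihilator of $W_\xi$ under the boundary pairing is the conjugate line $\overline{W_\xi}$. In the same way, $2\|\varphi\|\le\|\mathcal P^*\varphi\|$ for smooth $\varphi$ with boundary modes in these lines. By the Hahn--Banach theorem there is $s\in L^2$ with $(s,\mathcal P^*\varphi)=(\psi,\varphi)$ for all such $\varphi$.

In the interior, $\curl s=\psi-2is$ and $2i\dv s=\dv\psi$. This system is elliptic, so $s$ is smooth there. In a collar of $T_j$, expand $s$ in a Fourier series in $z$. In each mode, the normal component of the equation expresses $h$ in terms of $s_1$, $s_2$ and $\psi$. The other two components form a linear system of ordinary differential equations in $r$ for $(s_1,s_2)$, with coefficients polynomial in $\xi$. So each mode is smooth up to the boundary. Testing against fields $\varphi$ with a single mode shows that its boundary value lies in $W_\xi$.

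Let $\lambda(r)$ be a cutoff function supported in the collar and equal to $1$ near $T_j$. Then $\mathcal P(\lambda s)=\lambda\psi+\nabla\lambda\times s$ is smooth on $M_r$. Applying \eqref{apriori} to each mode of $\lambda s$, we see that the $L^2$ norms of these modes decay faster than any power of $|\xi|$. The differential equations give the same for all their $r$-derivatives. So $s$ is smooth up to the boundary.
\end{proof}

\section{Variation of a shortest orthogeodesic}\label{ortho}

In this section we fix a member of a smooth radial family with $R>R_0$, and a shortest orthogeodesic in it. Let $\delta(\alpha)$ be the length of its continuation. Its two ends determine points of the tori $\C/\Lambda_j$, which we call its \emph{feet}. Let $n_j$ be the number of feet on the $j$th torus, so that $\sum n_j=2$. When $n_j>0$ put
$$u_j=\frac{\ca_j}{2y\,n_j}.$$
Unless we say otherwise, $k,\tau,y,\sigma$ are evaluated at $r=R$.

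\subsection{Geometry near a tangency}
Develop the orthogeodesic into $\H^3$. It becomes the common perpendicular $o_1o_2$ of two axes $\gamma_1,\gamma_2$, with midpoint $o$. The open ball of radius $R$ about $o$ maps to $\hat M$ by a local isometry. Part (b) of the next lemma is a version of the packing estimate \cite[Theorem 4.4]{HK2}.

\begin{lemma}\label{pack}
\textup{(a)} Let $\sinh r_1=\tau/2$. The open ball of radius $r_1$ about $o$ embeds in $\hat M$. Its points at distance at least $R$ from both $\gamma_1$ and $\gamma_2$ map outside the open tubes of radius $R$.

\textup{(b)} If $\zeta+i\theta\neq0$ is the difference of two lifts to $\C$ of feet on the same torus, then
$$\zeta^2+\sigma^2\theta^2\ge w^2:=1.92\,y(1-y).$$
Moreover $u_j\ge0.83\,\tau$.
\end{lemma}

\begin{proof}
Consider a geodesic segment of $\hat M$ that starts in the ball of radius $R$ about $o$ and ends on the singular set. Let $o'$ be the endpoint of its development. We claim that, for $i=1,2$, either $o'\in\gamma_i$ or $d(o',\gamma_i)\ge2R$. Indeed, if $d(o',\gamma_i)<2R$, then by convexity the segment lifts to the extended tube of radius $2R$ about $\gamma_i$. There it can reach the singular set only at $r=0$.

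Note that $2r_1<R$. If the ball in (a) does not embed, there is a point $o''\neq o$ with the same image as $o$ and $d(o,o'')<2r_1$. The orthogeodesic through $o''$ develops to a segment $o_1'o_2'$ with midpoint $o''$. If $o'_l\in\gamma_i$, this segment is radial, hence perpendicular to $\gamma_i$. Two such incidences would force $o''=o$. So at least three of the four distances $d(o_i,o_l')$ are at least $2R$. In the hyperboloid model $o=(o_1+o_2)/(2\cosh R)$, and similarly for $o''$. Therefore
$$\cosh d(o,o'')\ge\frac{1+3\cosh2R}{4\cosh^2R}=1+\frac{\tau^2}2=\cosh2r_1,$$
a contradiction.

Now suppose that a point as in the second assertion of (a) maps into an open tube. The radius through it develops to a segment of length less than $R$, whose endpoint $o'$ is on neither axis. Then $d(o,o')<R+r_1$. But the claim gives
$$\cosh d(o,o')\ge\frac{\cosh2R}{\cosh R}=(1+\tau^2)\cosh R>\cosh(R+r_1).$$

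For (b) we may assume $|\theta|<\pi$ and $|\zeta|\le\log2$. The radial geodesics through the two lifts reach the singular set at $r=2R$. The chord joining their endpoints lies in the extended tube and misses its axis, so it has length at least $2R$. This says that $\cosh^22R\cosh\zeta-\sinh^22R\cos\theta\ge\cosh2R$, that is,
$$(\cosh\zeta-1)+\sigma^2(1-\cos\theta)\ge y(1-y).$$
Since $\cosh\zeta-1\le\zeta^2/1.92$ in this range, the first inequality follows. Discs of diameter $w$ about the feet are therefore embedded and disjoint in the metric $d\zeta^2+\sigma^2d\theta^2$. Thue's bound for disc packings gives $\sigma\ca_j\ge n_j\frac{\sqrt3}2w^2$, and so $u_j\ge0.83\,\tau$.
\end{proof}

Let $t$ be the coordinate along the line $o_1o_2$, measured from $o_1$, and choose cylindrical coordinates about $\gamma_1$ with the foot at $z=0$. A point of the hyperboloid can be written in two ways:
\begin{multline*}
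\big(\sqrt{1+|x|^2}\cosh t,\ \sqrt{1+|x|^2}\sinh t,\ x_1,\ x_2\big)\\
=(\cosh r\cosh\zeta,\ \sinh r\cos\theta,\ \sinh r\sin\theta,\ \cosh r\sinh\zeta).
\end{multline*}
The volume form is $dt\,dx$, and $|x|$ is the hyperbolic sine of the distance to the line. The real and imaginary parts of $N$ are orthogonal Killing fields of lengths $\sqrt{1+|x|^2}$ and $|x|$, and both preserve $|x|$. Put
$$a^2=0.23\,\tau^2,\qquad\rho=\frac1{\pi a^2}.$$

Let $G$ be the part of the solid cylinder $|x|\le a$ that lies between the two tubes. It meets them in discs $D_1,D_2$. The plane $t=R$ cuts $G$ into two halves, which have the same description in the coordinates of their respective tubes. On $D_i$ we have $dx=\cos\theta\cosh\zeta\,dA$. Also $\sin^2\theta\le0.23(1-\tau^2)$ and $\sinh^2\zeta\le0.23\,\tau^2(1-\tau^2)$ there, with $\tau^2\geq\frac13$. It follows that
\begin{equation}\label{disc}
\cos\theta\ge0.88+0.12\,\tau^2\ge0.92,\qquad\cosh^2\zeta\le1.0575 .
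\end{equation}

On each line $x=\text{const}$ in $G$, the distance to $o$ is greatest at the ends. There its hyperbolic cosine is
$$1+\frac{x_1^2}{1+\cos\theta}+\frac{x_2^2}{1+\cosh\zeta}\le1+\frac{0.23\,\tau^2}{1.88+0.12\,\tau^2}<1+\frac{\tau^2}{8+\tau^2/2}\le\cosh r_1 .$$
By Lemma \ref{pack}(a), $G$ embeds in the complement of the open tubes. The same is true if $R$ is replaced, as the radius of the tubes, by a slightly smaller $r$.

Define functions on $D_i$ by
$$F=\rho|\cosh z|^2,\qquad\chi=\tfrac12\rho\,(a^2-|x|^2).$$
Extend them by zero, to get functions $F_j,\chi_j$ on $T_j$ supported on $n_j$ disjoint discs. Let $\mu=\int_{D_i}F\,dA$. This is the mean over $|x|\le a$ of
$$\cos\theta\cosh\zeta+\frac{\sin^2\theta\sinh^2\zeta}{\cos\theta\cosh\zeta},$$
which lies between $1-\sin^2\theta/1.92$ and $1-\frac12(\sin^2\theta-\sinh^2\zeta)+1.1\sin^2\theta\sinh^2\zeta$. The means of $\sin^2\theta-\sinh^2\zeta$ and of $\sin^2\theta\sinh^2\zeta$ are $a^2/\sinh^22R$ and $a^4/(6\sinh^22R)$. Writing $v=1-\tau^2$, we conclude that $1-0.03v\le\mu\le1$. Also $F\le\rho\,(1+0.23v(1-v))$, so $\rho\mu/F\ge1-0.26v+0.23v^2\ge0.926$. Thus
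\begin{equation}\label{mu}
\mu\le1,\qquad F/\mu\le\frac3{2\tau^2}.
\end{equation}

\subsection{The basic inequality}
A superscript $\circ$ on a function on $T_j$ means that its mean has been subtracted. Define
\begin{multline*}
K^2=Q+\sum_j\bigg(\frac{n_j^2}{(2+1/y)\ca_j}+\sum_{\xi\ne0}\frac p{|\xi|^4}|F_{j,\xi}|^2+2k\|F_j^\circ\|\,\|\chi_j^\circ\|\bigg),\\
\text{where}\quad Q=\tfrac23\rho^2\int_G(1+|x|^2+|x|^4)\,dt\,dx .
\end{multline*}

\begin{proposition}\label{basic}
$-\dot\delta\le2(k-q_*)+q_*K\sqrt{(2+1/y)\ca}$.
\end{proposition}

\begin{proof}
We work with tubes of radius $r$ slightly less than $R$, and evaluate all the quantities above at $r$. They depend continuously on $r$, so the result will follow by letting $r\to R$.

Let $\omega=d_E(\tilde s+s)$ be given by Theorem \ref{hodge}. Let $\Xi_1,\Xi_2$ be the velocities of $\gamma_1,\gamma_2$, as in \eqref{lift}. The first variation formula gives $\dot\delta=\Re\langle\Xi_2-\Xi_1,N\rangle$, where the pairing is a constant.

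The function $\phi=\langle\tilde s+s,N\rangle$ on $G$ has $d\phi=\omega(\,\cdot\,,N)$. The field $\rho\bar N$ is divergence free and tangent to the side of $G$. Its flux through $D_1$, in the direction of increasing $t$, is $\rho\cosh\bar z\,dA$, which has integral $\rho\int dx=1$. The same holds on $D_2$ in the coordinates of the second tube, where $-N$ is given by the formula for $N$. Apply the divergence theorem to $\phi\rho\bar N$, and use \eqref{lift}:
$$\langle\Xi_2-\Xi_1,N\rangle=\int_G\rho\,\omega(N,\bar N)+\sum_{i=1}^2\int_{D_i}\rho\cosh\bar z\,\langle s^j+s,N\rangle\,dA .$$
In the last sum $j$ is the index of the torus containing $D_i$, and $N$ is written in the coordinates of that tube. We have $\langle s^j,N\rangle=(q_j-k)\cosh z$ and $\langle s,N\rangle=h\cosh z+ig\sinh r\sinh z$. Since $2\cosh\bar z\sinh z=\sinh2\zeta+i\sin2\theta$, we also have
$$i\rho\sinh r\cosh\bar z\sinh z=\bd_1\chi-i\tau\bd_2\chi .$$
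The constant modes of $h$ and $g$ vanish. Parseval's formula now gives
\begin{equation}\label{ddot}
\dot\delta=\Re\bigg[\int_G\rho\,\omega(N,\bar N)+\sum_j\Big(\mu n_j(q_j-k)+\sum_{\xi\ne0}\big(\bar F_{j,\xi}h_\xi+p\,\bar\chi_{j,\xi}f_\xi\big)\Big)\bigg].
\end{equation}

Fix $\epsilon>0$. Multiply \eqref{ddot} by $-2\epsilon$ and add $b(\omega)-\|\omega\|^2$, which is zero by Lemma \ref{energy}. We expand $b(\omega)$ by Proposition \ref{diag} and estimate three groups of terms.

First, the traceless symmetric part of $N\otimes\bar N$ has squared norm $\frac23(1+|x|^2+|x|^4)$. As $G$ embeds in $M_r$,
$$-2\epsilon\Re\int_G\rho\,\omega(N,\bar N)-\|\omega\|^2\le\epsilon^2Q .$$
Second, since $0<\mu\le1$ and $q_*<k$,
$$b_j^0-2\epsilon\mu n_j\Re(q_j-k)\le(2+1/y)\ca_jq_*^2+2\epsilon n_j(k-q_*)+\frac{\epsilon^2n_j^2}{(2+1/y)\ca_j}.$$
Third, consider a mode $\xi\ne0$, omit subscripts, and put $v=|\xi|^2h/p+\epsilon\chi$. Then $f-v=\beta-\epsilon\chi$, and
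\begin{align*}
b_\xi-2\epsilon\Re(\bar Fh+p\bar\chi f)&\le p|f-v|^2-p|v|^2-\frac{2\epsilon p}{|\xi|^2}\Re\big(\bar F(v-\epsilon\chi)\big)\\
&\le p|\beta-\epsilon\chi|^2+\epsilon^2\Big(\frac p{|\xi|^4}|F|^2+2k|F||\chi|\Big).
\end{align*}
The functions $\chi_j$ are Lipschitz. So we can choose the $\beta_\xi$ to make $\sum p|\beta_\xi-\epsilon\chi_{j,\xi}|^2$ as small as we like. Since $\dot\delta$ does not depend on this choice,
$$-2\epsilon\dot\delta\le4\epsilon(k-q_*)+(2+1/y)\ca\,q_*^2+\epsilon^2K^2 .$$
Divide by $2\epsilon$ and minimize over $\epsilon$.
\end{proof}

\subsection{Estimating $K$}
The sum involving $F_{j,\xi}$ is handled by the rearrangement method of Talenti \cite{Ta}.

\begin{lemma}\label{iso}
Consider a flat torus of area $S$ with no closed geodesic shorter than $w$. Let $0\le F\le F_0$ and $\int F=n$, and put $\vartheta=n/(SF_0)$. Then every smooth real function $\phi$ of mean zero satisfies
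$$\Big(\int F\phi\Big)^2\le\bigg(\frac{n^2S(1-\vartheta)^2}{12w^2}+\frac{F_0^2w^4}{24\pi^3}\bigg)\int|\nabla\phi|^2 .$$
\end{lemma}

\begin{proof}
A region of area $v$ has perimeter at least $I(v)$, where
$$I(v)^2=\min\{4w^2,\ 4\pi v,\ 4\pi(S-v)\}.$$
Indeed, if one boundary curve is essential then at least two are. Otherwise the discs bounded by the boundary curves cover the region or its complement, and the planar isoperimetric inequality applies. The integral of $F^\circ$ over such a region is at most
$$U(v)=F_0\min\{(1-\vartheta)v,\ \vartheta(S-v)\}.$$
We may assume that $\phi$ is a Morse function. Let $v(t)$ be the area of $\{\phi>t\}$. Then $\int F\phi\le\int U(v(t))\,dt$, and the coarea formula gives $\int|\nabla\phi|^2\ge\int I(v(t))^2|v'(t)|^{-1}dt$. By the Cauchy--Schwarz inequality, applied to $\pm\phi$, the lemma holds with the constant $\int_0^SU^2I^{-2}\,dv$.

Now $\int U^2dv=n^2S(1-\vartheta)^2/3$, which gives the first term. The two end intervals on which $I<2w$ add at most
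$$F_0^2\big((1-\vartheta)^2+\vartheta^2\big)\int_0^{w^2/\pi}v^2\Big(\frac1{4\pi v}-\frac1{4w^2}\Big)dv\le\frac{F_0^2w^4}{24\pi^3}.\qedhere$$
\end{proof}

Put $d=\dfrac{2\tau}{3(1+y)}$, and for $n=1,2$ define
$$\Gamma_n(u)=\frac{0.0965\,n^2}{1-y}\,\frac{(u-d)^2}u+\frac1u\Big(\frac1{2(1+2y)}-\frac{0.112}{1+y}\Big)+\frac k5+0.065+0.03\,y .$$

\begin{proposition}\label{Kbound}
$K^2\le\sum_{n_j>0}n_j\,\Gamma_{n_j}(u_j)$.
\end{proposition}

\begin{proof}
We begin with $Q$. On $D_1$,
$$\sqrt{1+|x|^2}\,\sinh(R-t)=\frac{kx_1^2}{1+\cos\theta}+\frac{\tau x_2^2}{1+\cosh\zeta}.$$
This bounds the thickness $R-t$ of each half of $G$. Using \eqref{disc}, the inequality $1+|x|^2+|x|^4\le(1+|x|^2)^{3/2}$, and $k+\tau=2/\sigma$, we get
\begin{equation}\label{t1}
\frac Q2\le\frac1{3\pi\sigma}\cdot\frac{1+\frac23a^2}{1.88+0.12\,\tau^2}\le\frac{0.0612}\sigma .
\end{equation}

Fix a torus with $n=n_j>0$, and write $u=u_j$ and $\vartheta=d/u$. Its area is $n\sigma u=2n\tau^2/(3\vartheta)$. The first term in its contribution to $K^2$ is
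\begin{equation}\label{t2}
\frac{n^2}{(2+1/y)\ca_j}=\frac n{2(1+2y)u}.
\end{equation}

The function $F_j/\mu$ has integral $n$. By \eqref{mu}, $\vartheta\le1$ and $\|F_j^\circ\|^2\le\frac{3n}{2\tau^2}(1-\vartheta)$. On each disc $\int\chi^2dx=a^2/(12\pi)$ and $\int\chi\,dx=a^2/4$. So \eqref{disc} gives
$$\|\chi_j^\circ\|^2\le\frac{na^2}{0.92\cdot12\pi}-\frac{n^2a^4}{16\cdot1.0575}\cdot\frac{3\vartheta}{2n\tau^2}\le\frac{n\tau^2}{48\pi}(1-0.7\,\vartheta).$$
Therefore
\begin{equation}\label{t3}
2k\|F_j^\circ\|\,\|\chi_j^\circ\|\le\frac{nk}5(1-0.84\,\vartheta)=n\Big(\frac k5-\frac{0.112}{(1+y)u}\Big).
\end{equation}

For the remaining term, let $\eta_1=\xi_1\sinh R$ and $\eta_2=\xi_2\cosh R$ be the frequencies in $\theta$ and $\zeta$. For every real $\lambda$,
\begin{align*}
\sinh R\cosh R\,\frac{|\xi|^4}p&=\frac{(\eta_1^2\cosh^2R+\eta_2^2\sinh^2R)^2}{\eta_1^2\cosh^4R+\eta_2^2\sinh^4R}\\
&\ge\big(1-(1-\lambda\cosh^2R)^2\big)\eta_1^2+\big(1-(1-\lambda\sinh^2R)^2\big)\eta_2^2,
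\end{align*}
because $A^2/A'\ge2\lambda A-\lambda^2A'$ for $A'>0$. Take $\lambda=2y/(1+0.3y)$. The two inner squares become $0.49y^2/(1+0.3y)^2$ and $1.69y^2/(1+0.3y)^2$. The first is less than $0.1$. The second minus $0.9y^2$ increases on $[0,\frac12]$ to a value less than $0.1$. So the right side is at least $0.9(\eta_1^2+\sigma^2\eta_2^2)$.

It follows that $\sum|\xi|^4|\phi_\xi|^2/p$ is at least $0.9\sigma$ times the Dirichlet integral of $\phi$ in the metric $d\zeta^2+\sigma^2d\theta^2$. In this metric the torus has area $2yn\sigma u$, and it has no closed geodesic shorter than $w$ by Lemma \ref{pack}(b). The measure $F_j\,dA/\mu$ has mass $n$ and density at most $F_0=3/(4y\tau^2)$, and $F_0w^2=1.44(1+y)$. By duality, Lemma \ref{iso} gives
\begin{equation}\label{t4}
\sum_{\xi\ne0}\frac p{|\xi|^4}|F_{j,\xi}|^2\le\frac{0.0965\,n^3u(1-\vartheta)^2}{1-y}+\frac{0.0031(1+y)^2}\sigma .
\end{equation}

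Finally, $\big(0.0612+0.0031(1+y)^2\big)/\sigma$ is convex in $y$. Comparing values at $0$ and $\frac12$ shows that it is at most $0.065+0.03y$. Add \eqref{t1}--\eqref{t4}, assigning half of $Q$ to each foot.
\end{proof}

Define
$$B=B(y)=2\sqrt3\,(1-y)^{-3/16}(1+y)^{-13/16}.$$
We can now state the inequality for the tube radius.

\begin{theorem}\label{speed}
If $R>R_0$ and $\ca\le2yB(y)$, then every shortest orthogeodesic satisfies
$$\dot\delta>-\frac{16\,k}{8-5y}.$$
\end{theorem}

\begin{proof}
We will show that for $n=1,2$ and $0.83\,\tau\le u\le B/n$,
\begin{equation}\label{goal}
B\,\Gamma_n(u)<\frac1{1+2y}+\frac{105}{(8-5y)^2}=\frac{(13+5y)^2}{(1+2y)(8-5y)^2}.
\end{equation}
By Lemma \ref{pack}(b) and the hypothesis, each $u_j$ lies in this range. Since $(2+1/y)\ca\le2(1+2y)B$, Propositions \ref{basic} and \ref{Kbound} then give
$$-\dot\delta<2k+\frac{2ky}{1+2y}\Big(\frac{13+5y}{8-5y}-1\Big)=\frac{16\,k}{8-5y}.$$

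Each $\Gamma_n$ is convex in $u$, and $\Gamma_1\le\Gamma_2$. So it is enough to check \eqref{goal} for $\Gamma_2(B/2)$, $\Gamma_1(B)$ and $\Gamma_2(0.83\tau)$.

We will bound several convex functions of $y\in[0,\frac12]$ by their chords. Products of negative powers of $1-y$, $1+y$ and $1+2y$ are convex; this covers $B$, $kB$, $kB/(1+2y)$ and $B/\sigma$. The function $(1+y)B=2\sqrt3\exp(\frac38\arctanh y)$ is convex as well. All five equal $2\sqrt3$ at $y=0$. At $y=\frac12$,
$$B<2.838,\qquad kB<4.915,\qquad B/\sigma<3.28,\qquad(1+y)B<4.257 .$$

\smallskip
\emph{The value $\Gamma_2(B/2)$.} We have $B\,\Gamma_2(B/2)=\frac1{1+2y}+I_1+I_2$, where
$$I_1=\frac{0.193(B-2d)^2}{1-y},\qquad I_2=B\Big(\frac k5+0.065+0.03y\Big)-\frac{0.224}{1+y}.$$
We need $(1-\frac58y)^2(I_1+I_2)<\frac{105}{64}$. From $(1+y)B\le3.465+1.585y$ and $\tau\ge1-y$ we get $0<B-2d\le2.132+0.787\frac y{1+y}$. As $\frac y{1+y}\le\frac13$,
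$$0.193(B-2d)^2\le0.878+0.688\tfrac y{1+y}\le0.878+0.688\big(y-\tfrac23y^2\big).$$
Also $(1-\frac58y)^2/(1-y)\le1-\frac14y+0.282y^2\le1$. Hence
$$(1-\tfrac58y)^2I_1\le0.878+0.47y-0.21y^2 .$$
The chords give $I_2\le0.918+0.603y-0.224(1-y)=0.694+0.827y$. Hence
$$(1-\tfrac58y)^2I_2\le0.694-0.04y-0.6y^2 .$$
The sum is $1.572+0.43y-0.81y^2<1.63<\frac{105}{64}$, as required.

\smallskip
\emph{The value $\Gamma_1(B)$.} This is smaller than $\Gamma_2(B/2)$, because
$$B\big(\Gamma_2(B/2)-\Gamma_1(B)\big)=\frac{0.0965}{1-y}\big((B-3d)^2-2d^2\big)+\frac1{2(1+2y)}-\frac{0.112}{1+y}$$
is at least $-0.086+0.25-0.112>0$.

\smallskip
\emph{The value $\Gamma_2(0.83\tau)$.} Using $\tau/(1-y)=1/\sigma$ and $B\le B/\sigma\le2\sqrt3$, we find
$$B\,\Gamma_2(0.83\tau)\le1.612\big(0.164+\tfrac23y\big)^2+kB\Big(0.2+\frac{0.468}{1+2y}\Big)+0.226+0.104y .$$
The right side is convex. It is less than $2.59$ at $y=0$ and less than $2.82$ at $y=\frac12$, so it is less than $2.59+0.46y$. On the other hand, the right side of \eqref{goal} is at least
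$$(1-2y+2y^2)+(1.64+2y)=2.64+2y^2>2.59+0.46y .\qedhere$$
\end{proof}

\section{Applications to hyperbolic Dehn surgery space}\label{applic}

\subsection{An effective Dehn surgery theorem}
The function
$$\Psi(y)=2y(1+y)^{-13/8}$$
is increasing on $[0,1]$, and $\Psi(\frac12)=(3/2)^{-13/8}$. Put $\ell_0=2\pi(3/2)^{13/16}=8.7348\ldots$.

\begin{theorem}\label{deform}
Suppose that the complete structure has horospherical tori, one for each cusp, which bound embedded cusp neighborhoods with disjoint interiors. Suppose that their total area is at most $2\sqrt3$, and that all the $c_j$ have the same length $\ell>\ell_0$ on them. Then the radial family exists for $0<\alpha\le2\pi$. If $\bar y\in(0,\frac12)$ is defined by $\Psi(\bar y)=\alpha^2/\ell^2$, then
$$\frac1{\cosh2R}\le\bar y,\qquad\ca\le2\bar yB(\bar y).$$
\end{theorem}

\begin{proof}
Fix $\ell'\in(\ell_0,\ell)$, and for now define $\bar y(\alpha)<\frac12$ using $\ell'$ in place of $\ell$. Define $\bar R>R_0$ by $\cosh2\bar R=1/\bar y$. Differentiating gives
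\begin{equation}\label{barrier}
\dot{\bar R}=-\frac{8\coth\bar R}{8-5\bar y},\qquad\big(\log(2\bar yB(\bar y))\big)^{\textstyle\cdot}=\frac2{1-\bar y}=2+\frac1{\sinh^2\bar R}.
\end{equation}
As $\alpha\to0$ we have $\alpha\sinh\bar R\to\ell'$ and $2\bar yB(\bar y)/\alpha^2\to2\sqrt3/\ell'^2$.

Choose $\ell''\in(\ell',\ell)$. In $\hat M_\alpha$, the class $c_j$ has length $\ell''$ on the tubular torus with $\alpha\sinh r=\ell''$. By (F1), these tori converge to the horospherical tori on which the $c_j$ have length $\ell''$, which are embedded and disjoint. Hence $R>\bar R$ for small $\alpha$. Also $\ca/\alpha^2\to1/\hat L^2\le2\sqrt3/\ell^2$, so $\ca<2\bar yB(\bar y)$ for small $\alpha$. By (F3) and \eqref{barrier}, the second inequality persists as long as $R\ge\bar R$.

Consider the set of $\alpha_1\le2\pi$ such that the family exists, with $R>\bar R$, on $(0,\alpha_1]$. It is nonempty, and it is open by (F2). Suppose that it contains $(0,\alpha_1)$. By (F4) there is a limit structure at $\alpha_1$, which has $R\ge\bar R>R_0$. By (F2) the family extends smoothly through $\alpha_1$.

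If $R=\bar R$ at $\alpha_1$, choose a shortest orthogeodesic there. For $\alpha$ slightly less than $\alpha_1$ its length satisfies $\delta\ge2R>2\bar R$, while $\delta=2\bar R$ at $\alpha_1$. So at $\alpha_1$,
$$\dot\delta\le2\dot{\bar R}=-\frac{16k}{8-5y}.$$
Since $y=\bar y$ and $\ca\le2yB(y)$ there, this contradicts Theorem \ref{speed}. Thus the set is all of $(0,2\pi]$. Now let $\ell'\to\ell$.
\end{proof}

We use the following result of \cite{GHMTY}: in a complete orientable hyperbolic $3$-manifold with any number of cusps, the maximal neighborhood of each rank two cusp has volume at least $\sqrt3$. Equivalently, its boundary has area at least $2\sqrt3$. So the next lemma applies with $A_0=2\sqrt3$.

\begin{lemma}\label{cusps}
Let $A_0\le2\sqrt3$, and suppose that the maximal neighborhood of each cusp has boundary area at least $A_0$. Then any horospherical tori of total area at most $A_0$, one for each cusp, bound embedded cusp neighborhoods with disjoint interiors.
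\end{lemma}

\begin{proof}
Expand small cusp neighborhoods at equal rates until a tangency occurs, and let $A_j$ be their boundary areas at this moment. We must show that $\sum A_j\ge A_0$. This is clear if a cusp touches itself.

Suppose that cusp $i$ touches cusp $j\neq i$. Lift the first to the horoball above height $1$ in the upper half space. The second then has a lift of diameter $1$, and its maximal neighborhood has a lift of diameter at least $(A_0/A_j)^{1/2}$. The translates of this horoball under the group of cusp $i$ have disjoint interiors, so their centers are at least this far apart. Hence $A_i\ge\frac{\sqrt3}2A_0/A_j$, and $A_i+A_j\ge(2\sqrt3A_0)^{1/2}\ge A_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{one} and \ref{many}]
Choose the horospherical tori on which every $c_j$ has length $\ell=(2\sqrt3)^{1/2}\hat L$. Their total area is $\sum\ell^2/\hat L_j^2=2\sqrt3$. If $\hat L\ge4.7$, then $\ell>8.74>\ell_0$. Apply Lemma \ref{cusps} and Theorem \ref{deform}.
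\end{proof}

With a smaller value of $A_0$, the same argument works for $\hat L>\ell_0/\sqrt{A_0}$. This gives the other two constants mentioned in the introduction.

\subsection{Volume estimates}
\begin{proof}[Proof of Theorem \ref{volume}]
Put $\nu=\alpha^2/\hat L^2=2\sqrt3\,\Psi(\bar y)$. By Theorem \ref{deform},
$$\frac1\nu-\frac1\ca\le\frac{(1+\bar y)^{13/8}-(1+\bar y)^{13/16}(1-\bar y)^{3/16}}{4\sqrt3\,\bar y}.$$
The numerator is a convex function minus a concave one, and it vanishes at $\bar y=0$. So the quotient is increasing. Its value at $\bar y=\frac12$ is less than $0.2056$, which is less than $\kappa:=8.12/(4\pi^2)$. Thus $\ca\le\nu/(1-\kappa\nu)$ throughout the deformation.

Setting $\alpha=2\pi$ gives the bound on $\ca$. For a smooth filling, $\ca$ is $2\pi$ times the total length of the cores. Finally, by (F3),
$$\Delta V=\int_0^{4\pi^2/\hat L^2}\frac{\ca}{4\nu}\,d\nu\le\int_0^{4\pi^2/\hat L^2}\frac{d\nu}{4(1-\kappa\nu)}=\frac{\pi^2}{8.12}\,\log\frac{\hat L^2}{\hat L^2-8.12}.\qedhere$$
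\end{proof}

\begin{thebibliography}{GHMTY}

\bibitem[Ad]{Ad} C. Adams, \emph{The noncompact hyperbolic 3-manifold of minimal volume}, Proc. Amer. Math. Soc. 100 (1987), 601--606.

\bibitem[Ag]{Ag} I. Agol, \emph{Bounds on exceptional Dehn filling}, Geom. Topol. 4 (2000), 431--449.

\bibitem[CM]{CM} C. Cao and G. R. Meyerhoff, \emph{The orientable cusped hyperbolic 3-manifolds of minimum volume}, Invent. Math. 146 (2001), 451--478.

\bibitem[Do]{Do} J. G. Dowty, \emph{A new invariant on hyperbolic Dehn surgery space}, Algebr. Geom. Topol. 2 (2002), 465--497.

\bibitem[FPS]{FPS} D. Futer, J. S. Purcell and S. Schleimer, \emph{Effective bilipschitz bounds on drilling and filling}, Geom. Topol. 26 (2022), 1077--1188.

\bibitem[GHMTY]{GHMTY} D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston and A. Yarmola, \emph{Hyperbolic 3-manifolds of low cusp volume}, arXiv:2109.14570.

\bibitem[HK1]{HK1} C. D. Hodgson and S. P. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998), 1--59.

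\bibitem[HK2]{HK2} C. D. Hodgson and S. P. Kerckhoff, \emph{Universal bounds for hyperbolic Dehn surgery}, Ann. of Math. 162 (2005), 367--421.

\bibitem[HK3]{HK3} C. D. Hodgson and S. P. Kerckhoff, \emph{The shape of hyperbolic Dehn surgery space}, Geom. Topol. 12 (2008), 1033--1090.

\bibitem[LM]{LM} M. Lackenby and R. Meyerhoff, \emph{The maximal number of exceptional Dehn surgeries}, Invent. Math. 191 (2013), 341--382.

\bibitem[LP]{LP} P. D. Lax and R. S. Phillips, \emph{Local boundary conditions for dissipative symmetric linear differential operators}, Comm. Pure Appl. Math. 13 (1960), 427--455.

\bibitem[Pu]{Pu} J. S. Purcell, \emph{Cusp shapes under cone deformation}, J. Differential Geom. 80 (2008), 453--500.

\bibitem[Ta]{Ta} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976), 697--718.

\bibitem[Th]{Th} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

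\end{thebibliography}

\end{document}
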